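\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\val}{val}

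\title{Algebraic $\ZZ^d$-actions that are factors of subshifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finitely generated algebraic $\ZZ^d$-actions are topological factors of $\ZZ^d$-subshifts of finite type: they are exactly those whose unitary variety has dimension at most $d-2$. In particular, for $d\geq 2$ every $\ZZ^d$-action by automorphisms of a torus is such a factor, with no hyperbolicity assumption. The covers are built from a network of staircase paths along which finitely many local rules check linear equations to arbitrary precision. As an application, we compute the least number of extra dimensions needed to simulate a given finitely generated algebraic action.
\end{abstract}

\maketitle

\section{Introduction}

Markov partitions present every hyperbolic automorphism of a torus as a topological factor of a subshift of finite type (SFT)~\cite{AW,Bowen}. Hyperbolicity is essential here. Lindenstrauss and Schmidt~\cite{LiS} proved that every continuous equivariant map from a mixing SFT to an irreducible, ergodic and nonexpansive automorphism of a compact connected abelian group is constant.

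Over larger groups, computation can take the place of hyperbolicity. Barbieri, Carrasco-Vargas and Rojas~\cite{BCR} extended Hochman's simulation theorem~\cite{Hochman} and its successors to spaces of positive dimension. They deduced that all finitely presented algebraic actions of a recursively presented self-simulable group are factors of SFTs. The groups $\ZZ^d$ are not self-simulable~\cite{BSS}, so this leaves open the classical setting of algebraic dynamics~\cite{Schmidt}.

\begin{question}\label{q:main}
Which finitely generated algebraic $\ZZ^d$-actions are topological factors of $\ZZ^d$-SFTs?
\end{question}

The usual way to produce symbolic covers of these actions is to sum translates of a homoclinic point. This was done for expansive actions by Einsiedler and Schmidt~\cite{ES}, and for the harmonic model by Schmidt and Verbitskiy~\cite{SV}. The closest earlier result is due to Lind, Schmidt and Verbitskiy~\cite{LSV}: the action defined by one irreducible polynomial is a factor of a full shift if the zeros of that polynomial on the unit torus form a set of dimension at most $d-2$. Covers by full shifts cannot answer Question~\ref{q:main}, because nontrivial factors of full shifts have positive entropy. For instance, they miss every action on a torus when $d\geq2$.

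We give a complete answer. Let $M$ be a finitely generated module over $R=\ZZ[u_1^{\pm1},\dots,u_d^{\pm1}]$ and let $\ZZ^d\curvearrowright X_M$ be the dual action. Write $\VV(M)\subset(\CC^\times)^d$ for the zero set of the annihilator of $M$. The \define{unitary variety} of $M$ is the real algebraic set $\UU(M)=\VV(M)\cap\Sph^d$, where $\Sph$ is the unit circle. We set $\dim\varnothing=-\infty$.

\begin{maintheorem}\label{thm:A}
Let $d\geq1$ and let $M$ be a finitely generated $R$-module. Then $\ZZ^d\curvearrowright X_M$ is a topological factor of a $\ZZ^d$-SFT if and only if $\dim\UU(M)\leq d-2$.
\end{maintheorem}

The action is expansive exactly when $\UU(M)=\varnothing$~\cite[Theorem 6.5]{Schmidt}. Thus the condition amounts to expansiveness for $d=1$, and is much weaker for $d\geq2$. Most of our work goes into the following case.

\begin{maintheorem}\label{thm:B}
Let $d\geq2$ and let $M$ be a finitely generated $R$-module with $\dim_{\CC}\VV(M)\leq d-2$. Then $\ZZ^d\curvearrowright X_M$ is a topological factor of a $\ZZ^d$-SFT. In particular, this holds for every action of $\ZZ^d$ by automorphisms of a torus.
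\end{maintheorem}

To see the difficulty, consider two commuting toral automorphisms with a common neutral direction. A coarse itinerary does not determine the neutral coordinate of a point continuously. A cover must therefore store this coordinate separately, and check that its copies at distance $L$ agree to about $\log L$ digits. The check depends on the entire itinerary between the two copies, which has of the order of $L$ bits. This is as much as an SFT can send across a line of length $L$, and the checks of infinitely many scales must share the same plane. The soficity criteria derived from the fixed-point method~\cite{DRS,CGPV} are designed for smaller flows of information.

Our solution is to run the checks along staircase paths. The steps of a staircase are stacked in a narrow band, so the data used at one scale can be steered around the computations of all smaller scales. A spectral splitting with polynomial bounds then turns the approximate checks into an exact point of $X_M$.

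Theorem~\ref{thm:A} also yields an optimal simulation theorem for algebraic actions.

\begin{maintheorem}\label{thm:C}
Let $M$ be a finitely generated $R$-module and $t\geq0$. The action of $\ZZ^{d+t}$ on $X_M$ induced by the projection onto $\ZZ^d$ is a topological factor of an SFT if and only if $t\geq\dim\UU(M)-d+2$. Hence two extra dimensions always suffice, and one suffices if and only if $\ZZ^d\curvearrowright X_M$ has finite entropy.
\end{maintheorem}

\subsection{Paper organization}
Section~\ref{sec:prelim} fixes notation and states the soficity theorems we use. The necessity in Theorem~\ref{thm:A} is proved in Section~\ref{sec:obstruction}. Section~\ref{sec:network} contains the symbolic construction, which involves no algebra, and Section~\ref{sec:codim2} applies it to prove Theorem~\ref{thm:B}. In Section~\ref{sec:classification} we finish the proofs of Theorems~\ref{thm:A} and~\ref{thm:C} and give examples.

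\section{Preliminaries}\label{sec:prelim}

\subsection{Shift spaces}
The group $\ZZ^d$ acts on functions $x$ defined on $\ZZ^d$ by $(u^m x)(p)=x(p+m)$. For a finite set $\mathcal A$, an \define{SFT} is a subset of $\mathcal A^{\ZZ^d}$ defined by finitely many forbidden patterns. An \define{SFT cover} of an action is a continuous equivariant surjection onto it from an SFT. A subshift with an SFT cover is \define{sofic}. A subshift is \define{effectively closed} if it is defined by a recursively enumerable set of forbidden patterns. The existence of an SFT cover is preserved by factors, finite products and changes of basis of $\ZZ^d$.

\subsection{Algebraic actions}
Let $\TT=\RR/\ZZ$. The ring $R$ acts on functions from $\ZZ^d$ to any abelian group. A finitely generated module $M$ is the quotient of some $R^k$ by the rows of a finite matrix $A$ over $R$, and then
\[X_M=\{x\in(\TT^k)^{\ZZ^d}: Ax=0\}.\]
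An embedding of modules $M\to M'$ gives a factor map $X_{M'}\to X_M$. We abbreviate $X_{R/(f)}$ by $X_f$ and $\UU(R/(f))$ by $\UU(f)$, and write $\|f\|_1$ for the sum of the absolute values of the coefficients of $f$.

The set $\UU(M)$ is the union of the sets $\UU(R/\mathfrak p)$ over the associated primes $\mathfrak p$ of $M$, and each such $R/\mathfrak p$ embeds in $M$. A nonprincipal prime $\mathfrak p$ contains two coprime elements. Therefore $\dim_\CC\VV(R/\mathfrak p)\leq d-2$, and also $\dim\UU(R/\mathfrak p)\leq d-2$ by~\cite[Lemma 2.6]{LSV}.

\subsection{Two sources of sofic subshifts}

\begin{theorem}[\cite{AS,DRS}]\label{thm:stripes}
Let $Z\subset\mathcal A^\ZZ$ be an effectively closed subshift and $\ell\colon\ZZ^2\to\ZZ$ a surjective homomorphism. Then $\{\gamma\circ\ell:\gamma\in Z\}$ is sofic.
\end{theorem}

\begin{theorem}[\cite{Mozes}, see also \cite{ASadic}]\label{thm:mozes}
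Let $\sigma$ be a substitution sending each letter of a finite alphabet to a $2\times2$ block. The configurations all of whose finite patterns occur in some iterate $\sigma^j(b)$ of a letter $b$ form a sofic subshift.
\end{theorem}

A configuration $\beta\in\mathcal A^{\ZZ^2}$ is \define{automatic} if the set $\mathcal K$ of maps $p\mapsto\beta(2^jp+c)$, with $j\geq0$ and $c\in\{0,\dots,2^j-1\}^2$, is finite. Let $\val$ denote the $2$-adic valuation. By the B\"uchi--Bruy\`ere theorem~\cite{BHMV}, applied to each quadrant, $\beta$ is automatic whenever its level sets are first-order definable from addition, order and the function $x\mapsto2^{\val(x)}$.

\begin{lemma}\label{lem:automatic}
The orbit closure of an automatic configuration is sofic.
\end{lemma}

\begin{proof}
The configuration $\widetilde\beta(p)=(\gamma(p))_{\gamma\in\mathcal K}$ is fixed by a $2\times2$ substitution on the letters occurring in it. Add one letter whose image is the block $\widetilde\beta|_{\{-1,0\}^2}$. The subshift in Theorem~\ref{thm:mozes} is then the orbit closure of $\widetilde\beta$, which factors onto that of $\beta$.
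\end{proof}

\section{An obstruction to covers of finite type}\label{sec:obstruction}

We use the familiar fact that two configurations of an SFT which agree on a thick hyperplane can be spliced along it. For $d=1$, Lindenstrauss and Schmidt~\cite{LiS} exploit that the neutral component of an orbit cannot decay. In higher rank it can decay pointwise, but its mean square along hyperplanes is conserved.

\begin{proposition}\label{prop:obstruction}
If $M$ is finitely generated and $\dim\UU(M)\geq d-1$, then $X_M$ has no SFT cover.
\end{proposition}

\begin{proof}
Some associated prime $\mathfrak p$ has $\dim\UU(R/\mathfrak p)\geq d-1$. It is principal, say $\mathfrak p=(f)$, and $X_f$ is a factor of $X_M$. If $f=0$, then $X_f$ has infinite entropy and we are done. Assume $f\neq0$ and suppose that $\pi\colon Y\to X_f$ is a cover by an SFT $Y\subset\mathcal A^{\ZZ^d}$.

Choose a basis of $\ZZ^d$ whose first coordinate is injective on the support of $f$. After multiplying by a monomial,
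\[f=\sum_{i=0}^a f_iu_1^i,\qquad f_i\in\ZZ[u_2^{\pm1},\dots,u_d^{\pm1}],\quad f_0\neq0,\quad f_a\in\ZZ\setminus\{0\}.\]
Since $\UU(f)\neq\varnothing$, we have $a\geq1$ and $\|f\|_1\geq2$. The projection of $\UU(f)$ to the last $d-1$ coordinates has finite fibers. Its image is a semialgebraic subset of $\Sph^{d-1}$ of full dimension, so it has nonempty interior $\Theta$. The set $\Theta$ is invariant under complex conjugation. Selecting a root of modulus one over $\Theta$, we obtain bounded Borel functions $\lambda,q_0,\dots,q_{a-1}$ on $\Sph^{d-1}$ such that
\begin{equation}\label{eq:root}
1_\Theta(z)f(\zeta,z)=(\zeta-\lambda(z))\sum_{i<a}q_i(z)\zeta^i,\qquad|\lambda|=1,\qquad q_{a-1}=f_a1_\Theta.
\end{equation}
When $d=1$, the space $\Sph^{d-1}$ is a point, and the entropies below are logarithms of cardinalities or Shannon entropies.

\smallskip\noindent\emph{A family of infinite entropy.}
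Take a real, even, summable function $\psi$ on $\ZZ^{d-1}$ with $\psi(0)=1$ whose Fourier transform $\widehat\psi$ is smooth and has support inside $\Theta$. Put $\eta=1/(8\|\psi\|_1)$ and
\[K=\{\psi*b: b\in[-\eta,\eta]^{\ZZ^{d-1}}\}.\]
This set is compact and invariant, and its elements are bounded by $1/8$. Choose a finite index subgroup $\Lambda\leq\ZZ^{d-1}$ with $\sum_{m\in\Lambda\setminus\{0\}}|\psi(m)|\leq1/2$. Convolution by $\psi|_\Lambda$ has an inverse of norm at most $2$ on $\ell^\infty(\Lambda)$. Hence the restrictions of elements of $K$ to $\Lambda$ include all of $[-\eta/2,\eta/2]^\Lambda$, and $K$ has infinite topological entropy.

The monomials $u^p$ with $0\leq p_1<a$ are $\ZZ$-independent in $R/(f)$. By duality, points of $X_f$ take arbitrary values on these $a$ hyperplanes. Let $Y'$ be the set of $y\in Y$ such that $\pi(y)(i,\cdot)=0$ for $0\leq i<a-1$ and $\pi(y)(a-1,\cdot)$ is the reduction modulo $1$ of an element $\kappa(y)\in K$. Then $\kappa\colon Y'\to K$ is a factor map of $\ZZ^{d-1}$-actions.

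\smallskip\noindent\emph{Splicing.}
Fix $r\geq a$ larger than the diameters of the forbidden patterns of $Y$. Take it so large that agreement of $y,y'$ on $[-r,r]^d$ puts $\pi(y)(0)$ and $\pi(y')(0)$ at distance less than $\varepsilon=1/(4\|f\|_1)$. Let $H=\{p:|p_1|\leq2r\}$.

Suppose that $y,y'\in Y'$ agree on $H$. Let $y''\in Y$ equal $y$ on $\{p_1\geq0\}$ and $y'$ on $\{p_1\leq0\}$. There are unique real functions $h^+,h^-$ of modulus less than $\varepsilon$ with
\[h^+\equiv\pi(y'')-\pi(y)\ \text{ on }\{p_1\geq0\},\qquad h^-\equiv\pi(y'')-\pi(y')\ \text{ on }\{p_1<a\}.\]
The function $fh^+$ on $\{p_1\geq0\}$ is integer valued and smaller than $1$ in modulus, so it vanishes. Likewise $fh^-=0$ on $\{p_1<0\}$. By uniform continuity of $\pi$, $h^\pm(p)\to0$ uniformly as $p_1\to\pm\infty$. Finally, $h^--h^+$ is zero on $\{0\leq p_1<a-1\}$ and equals $\kappa(y)-\kappa(y')$ on $\{p_1=a-1\}$. Indeed these identities hold modulo $1$, and both sides are bounded by $1/4$.

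\smallskip\noindent\emph{Conservation.}
By the variational principle and the amenability of $\ZZ^{d-1}$, there is a $\ZZ^{d-1}$-invariant probability measure $\mu$ on $Y'$ such that $\kappa_*\mu$ has entropy greater than $(4r+1)\log|\mathcal A|$. Draw $(y,y')$ from the relatively independent self-joining of $\mu$ over the restriction to $H$. Let $T$ be the unitary representation of $\ZZ^{d-1}$ on $L^2$ of this joining. The spectral theorem defines $\phi(T)$ for each bounded Borel function $\phi$ on $\Sph^{d-1}$. For $\pm j\geq0$ put
\[N_j^\pm=\sum_{i<a}q_i(T)\,h^\pm(j+i,0)\in L^2.\]
By~\eqref{eq:root} and $fh^\pm=0$, we have $N^\pm_{j+1}=\lambda(T)N^\pm_j$ whenever both sides are defined. So $\|N_j^\pm\|_2$ does not depend on $j$. It tends to zero as $j\to\pm\infty$, and therefore
\[0=N_0^--N_0^+=f_a\,1_\Theta(T)G,\qquad\text{where }G=\kappa(y)(0)-\kappa(y')(0).\]
By the definition of $K$, $\phi(T)G=0$ for every smooth $\phi$ that vanishes on the support of $\widehat\psi$. Thus the spectral measure of $G$ is carried by $\Theta$, and $G=0$. By invariance $\kappa(y)=\kappa(y')$ almost surely, which means that $\kappa$ is $\mu$-almost everywhere a function of $y|_H$. Then $\kappa_*\mu$ has entropy at most $(4r+1)\log|\mathcal A|$, a contradiction.
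\end{proof}

\section{Checking computations along a network}\label{sec:network}

In this section and the next, $d\geq2$ and $\ZZ^d=\ZZ^2\times\ZZ^{d-2}$. All the geometry takes place in $\ZZ^2$. A \define{column alphabet} is a set $\mathcal A^{\ZZ^{d-2}}$ with $\mathcal A$ finite. A relation between column alphabets is \define{local} if it is an SFT over the product alphabet. For $d=2$ these are just finite sets and arbitrary relations.

\subsection{The network}
For $w=(1,\pm1)$ let $\ell_w(p)=p_1\mp p_2$, so that $\ell_w(w)=0$. Set
\[\mathcal C=\{3,5,6,10,11,13\}+16\ZZ,\qquad L_n=2^{2n+5},\qquad\tau_n=\lfloor n/2\rfloor.\]
Note that $\mathcal C=-\mathcal C$.

\begin{definition}
A \define{segment} of level $n\geq10$ is a triple $(V,e,w)$, with $e\in\{e_1,e_2\}$, $w=(1,\pm1)$ and $V=2^na$ for some $a\in\ZZ^2$, such that
\begin{enumerate}
\item[(S1)] the coordinate shared by $a$ and $a+e$ belongs to $\mathcal C$;
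\item[(S2)] $\ell_w(a)$ and $\ell_w(a+e)$ belong to $[2,16]+2^{n+5}\ZZ$.
\end{enumerate}
We picture it as the lattice path from $V$ to $V+2^ne$.
\end{definition}

The set of segments of level $n$ is invariant under $L_n\ZZ^2$. For $z\in L_n\ZZ^2$ define the \define{node} $q_n(z)=z+2^n(5,3)$.

\begin{lemma}\label{lem:connected}
Let $z\in L_n\ZZ^2$. Segments of level $n$ join $q_n(z)$ to $q_n(z+L_nw)$ by a path of length $2L_n$, for each $w$. They also join $q_n(z)$ to $z+2^{n+1}(5,3)$ by a path of length $2^{n+3}$.
\end{lemma}

\begin{proof}
Take $z=0$ and divide by $2^n$. For $w=(1,\pm1)$, repeat the steps $(8,0)$ and $(0,\pm8)$ starting from $(5,3)$. For the last claim use $(5,3)\to(10,3)\to(10,6)$ with $w=(1,1)$. All unit edges of these paths satisfy (S1) and (S2).
\end{proof}

A \define{verifier} consists of two column alphabets $\Sigma,\Delta$ and local relations $\mathcal R\subset\Sigma\times\Delta\times\Sigma$ and $\mathcal E_{e_1},\mathcal E_{e_2}\subset\Delta\times\Delta$. An \define{input} is a map $s\colon\ZZ^2\to\Sigma$. A \define{memory} $r$ assigns a symbol $r(V,j)\in\Delta$ to each $j\geq0$ and $V\in2^{j+2}\ZZ^2$.

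\begin{definition}\label{def:accept}
Given $s$ and $r$, a segment $(V,e,w)$ of level $n$ is \define{accepted} if there are symbols $s_{i,j}\in\Sigma$ and $t_{i,j}\in\Delta$ such that, for $0\leq i<2^n$ and $0\leq j<\tau_n$,
\begin{gather*}
s_{i,0}=s(V+ie),\qquad t_{0,j}=r(V,j),\qquad t_{2^n,j}=r(V+2^ne,j),\\
(s_{i,j},t_{i,j},s_{i,j+1})\in\mathcal R,\qquad(t_{i,j},t_{i+1,j})\in\mathcal E_e.
\end{gather*}
\end{definition}

The segments of each level, and the domain of each $r(\cdot,j)$, are periodic with a period that is a power of $2$. They can therefore be translated by any $2$-adic vector $\theta\in\ZZ_2^2$, which we call a \define{phase}. Let $\mathcal N$ be the space of triples $(\theta,s,r)$ in which $r$ is a memory with phase $\theta$ and all segments with phase $\theta$ are accepted. We give it the topology of pointwise convergence and the action of $\ZZ^d$ by translations.

\begin{theorem}\label{thm:network}
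For every verifier there are a $\ZZ^d$-SFT $Y$ and a continuous equivariant map $Y\to\mathcal N$ whose image contains all triples in $\mathcal N$ with phase $0$.
\end{theorem}

\subsection{Registers, frames and boxes}
We describe the geometry for phase $0$. The symbol $r(V,j)$ will be written on the \define{register}
\[\{V_1+2^j\}\times[V_2-2^j,V_2+2^j].\]
Registers are pairwise disjoint, since $j$ is the valuation of the first coordinate and $V\in2^{j+2}\ZZ^2$. The register of $(V,j)$ contains $V+2^jw$ for both values of $w$.

A \define{candidate} is defined like a segment, with $32\ZZ$ in place of $2^{n+5}\ZZ$ in (S2). Its \define{class} is $(e,w,a\bmod32,n\bmod5)$, so there are finitely many classes. When discussing one class we use the coordinates $p=xe+yw$ and the square grid they define on $\ZZ^2$. Here $x=\pm\ell_w(p)$, and up to sign $y$ is the coordinate of $p$ that is constant along $e$.

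The \define{frame} of a candidate is the rectangle $V+[0,2^n]e+[0,2^{n-1}]w$. Its \define{rows} are its horizontal sections at heights $0,1,2,4,\dots,2^{n-1}$. Its \define{skeleton} consists of the rows and the two vertical sides.

\begin{lemma}\label{lem:separation}
Let $F,F'$ be distinct frames of the same class, of levels $n\geq k$ respectively. If $k=n$, they are disjoint. If $k<n$, then the $x$-range of $F'$ avoids the sides of $F$, and its $y$-range is at distance at least $2^{k-1}$ from every row of $F$.
\end{lemma}

\begin{proof}
Frames of the same class and level differ by an element of $2^{n+5}\ZZ^2$. If $k<n$, then $k\leq n-5$. Divide all coordinates by $2^k$. The sides of $F$ have $x\in32\ZZ$, whereas $F'$ has $x\in\pm[2,16]+32\ZZ$. The rows of $F$ have $y\in([0,1]\cup\{2,4,8\})+16\ZZ$. This set is at distance at least $1/2$ from $\mathcal C+[0,1/2]$, which contains the $y$-range of $F'$.
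\end{proof}

The \define{box} of a segment is the part of its frame of height at most $2^{\tau_n}$. Its \define{floor} and \define{roof} are its lowest and highest rows. For $0\leq j<\tau_n$, the row at height $2^j$ is \define{track} $j$. The tracks cut the box into \define{storeys}, numbered $0,\dots,\tau_n$ from the bottom. By Lemma~\ref{lem:separation}, two distinct boxes of one class are either disjoint, or one lies in the interior of a storey of the other.

\begin{lemma}\label{lem:background}
There is a sofic $\ZZ^2$-subshift $\Omega$ with a continuous equivariant phase map $\Omega\to\ZZ_2^2$, whose configurations mark some edges as register edges and, for each class, some grid edges as floor, track, roof or side edges. It has the following properties.
\begin{enumerate}
\item In a configuration with phase $\theta$, all registers and boxes with phase $\theta$ are correctly marked. The only marked edges of a class that meet a box of that class belong to boxes contained in it.
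\item Some configuration has phase $0$ and no marks other than those of its registers and boxes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta$ record the edges of all registers and, for each class, the edges of the bottom rows, other rows and sides of all frames. Let it also record the parity of $\val(\ell(p))$ for the four forms $\ell(p)=p_1,p_2,p_1\pm p_2$, with value $0$ where $\ell(p)=0$. All these sets are definable as in Section~\ref{sec:prelim}. One quantifies over the powers of two $N=2^n$ and $2^j$, and notes that $n\bmod5$ is determined by $N\bmod31$. Hence the orbit closure of $\beta$ is sofic.

Let $\omega$ be a limit of translates $\beta(\cdot-m_i)$, and pass to a subsequence with $m_i\to\theta$ in $\ZZ_2^2$. A number $\vartheta\in\ZZ_2$ is determined by the parities of $\val(x-\vartheta)$ for $x\in\ZZ$, even with finitely many exceptions. Indeed, if $\vartheta'\neq\vartheta$, then $\val(x-\vartheta')$ is constant for $x$ close to $\vartheta$. So $\omega$ determines $\theta$, equivariantly and, by compactness, continuously.

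Next, let $\ell$ be one of the four forms or its negative. Let $\alpha$ be a partial function from $\ZZ_2$ to a finite set, computed by an algorithm that reads binary digits. Consider the sequences $\gamma=(\gamma_1,\gamma_2)$ for which there is $\vartheta\in\ZZ_2$ with
\[\gamma_1(x)=\val(x-\vartheta)\bmod2,\qquad\gamma_2(x)=\alpha(x-\vartheta)\]
wherever the respective right side is defined. They form a subshift. It is effectively closed, being the projection of an effectively closed subset of a product of Cantor spaces. By Theorem~\ref{thm:stripes} we may add a layer $\gamma\circ\ell$ and remain sofic. We require $\gamma_1\circ\ell$ to equal the parity recorded in $\omega$, which forces $\vartheta=\ell(\theta)$. Thus each site $p$ can read $\alpha(\ell(p-\theta))$ whenever this is defined.

We add two such layers for each class. In what follows, coordinates are taken relative to $\theta$.
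\begin{itemize}
\item Let $c\in[2,16]$ be the residue of $\ell_w(a)$ modulo $32$. A candidate has level $n=\val(\ell_w(V))-\val(c)$, and it is a segment exactly when $\ell_w(V)\equiv2^nc\pmod{L_n}$. So its corner $V$ can read whether it is a segment.
\item A row with ordinate $y$, other than the bottom row, has height $2^j$ with $j=\val(y)$. Its frame has level $n=\val(y-2^j)-\val(c')$, where $c'\in\mathcal C$ is the ordinate of $a$, whose valuation is determined by the class. So the row can read whether $j=\tau_n$. Call it \emph{final} in that case.
\end{itemize}
Now give each vertex of a skeleton a bit. The bit at $V$ is on exactly when the candidate is a segment. Bits agree across skeleton edges, except that a side edge going up from a final row has its upper vertex off. Skeleta of one class are disjoint, so these rules determine the bits on every frame. The edges with both ends on are precisely the skeleton edges of the boxes. We mark them according to their type, the final row being the roof.

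Every finite window of $\omega$ agrees with $\beta(\cdot-m_i)$ for large $i$, so Lemma~\ref{lem:separation} gives (1). Taking $\omega=\beta$ gives (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:network}}
Each storey must copy a word from its bottom to its top while avoiding the smaller boxes inside it. We express this by labeling edges with elements of a free group, in the spirit of van Kampen diagrams and of Conway and Lagarias~\cite{CL}.

\smallskip\noindent\emph{The rules.}
Write $\Sigma=\Sigma_0^{\ZZ^{d-2}}$. A \define{label} is a map from $\ZZ^{d-2}$ to the ball of radius $100$ in the free group on $\Sigma_0$. Labels are multiplied pointwise, and elements of $\Sigma$ are called \define{letters}.

A configuration of $Y$ has a layer in an SFT cover of $\Omega$, constant along $\ZZ^{d-2}$. It has an input layer $s\colon\ZZ^2\to\Sigma$, and a memory layer $\ZZ^2\to\Delta$ that is constant across register edges. For each class it has a layer $t\colon\ZZ^2\to\Delta$, and each face of the grid puts a label on each of its four edges. Thus every edge has two labels. For each class we impose the following rules.
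\begin{enumerate}
\item[(R1)] The labels of each face satisfy $\mathrm{bottom}\cdot\mathrm{right}=\mathrm{left}\cdot\mathrm{top}$.
\item[(R2)] The two labels of an edge agree, unless it is a floor, track or roof edge.
\item[(R3)] The labels of side edges, the lower labels of floor edges and the upper labels of roof edges are trivial. The remaining labels of floor, track and roof edges are letters.
\item[(R4)] The upper label of a floor edge from $p$ to $p+e$ is $s(p)$.
\item[(R5)] A track edge from $p$ to $p+e$ with lower label $b$ and upper label $b'$ satisfies $(b,t(p),b')\in\mathcal R$ and $(t(p),t(p+e))\in\mathcal E_e$. At both ends of a track, $t$ agrees with the memory layer.
\end{enumerate}
These rules are local, so $Y$ is an SFT. Reading the phase, the input and the registers is a continuous equivariant map.

\smallskip\noindent\emph{Every segment is accepted.}
Consider a storey of a box. The maximal boxes of the same class inside it are disjoint, and by (R3) the outer labels along their boundaries are trivial. Replace all labels inside these boxes by trivial ones. Now (R1) holds on every face of the storey, and the two labels of each interior edge agree. The sides carry trivial labels, so the product along the bottom equals the product along the top. Both are products of $2^n$ free generators, so they agree letter by letter.

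Let $(s_{i,j})_i$ be this word for storey $j$, and let $(t_{i,j})_i$ be the values of $t$ on track $j$. The ends of track $j$ lie in the registers of $(V,j)$ and $(V+2^ne,j)$. Rules (R4) and (R5) now give Definition~\ref{def:accept}.

\smallskip\noindent\emph{Every triple with phase $0$ occurs.}
Let $(0,s,r)\in\mathcal N$. Use the background of Lemma~\ref{lem:background}(2), write $s$ and $r$, and choose symbols as in Definition~\ref{def:accept} for each segment. Write the $t_{i,j}$ on the tracks. It remains to find the labels.

Fix a class, a box of level $n$ with $x$-range $I=[x_0,x_0+2^n]$, and its storey $j$. We shall construct a function $\varphi$ from the storey to $[0,2^n]$ such that:
\begin{enumerate}
\item[(i)] $\varphi(x,y)=x-x_0$ on the boundary of the storey;
\item[(ii)] $\varphi$ is $96$-Lipschitz in each variable;
\item[(iii)] $\varphi$ is constant on each box of the class inside the storey.
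\end{enumerate}

For $2\leq k\leq n-5$, let $E_k\subset\RR$ be the union of the $x$-ranges of the boxes of this class with level at most $k$. It is empty for $k<10$. The set $E_k\setminus E_{k-1}$ is $L_k$-periodic and has measure at most $2^k$ per period. Summing over levels, we find $\mu_k\geq63/64$ such that
\[\bigl|\,|J\setminus E_k|-\mu_k|J|\,\bigr|\leq2^{k+1}\qquad\text{for every interval }J.\]
In particular $|I\setminus E_k|\geq2^{n-1}$. Define
\[\varphi_k(x)=2^n\,\frac{|[x_0,x]\setminus E_k|}{|I\setminus E_k|}.\]
This function is $2$-Lipschitz, is constant on each interval in $E_k$, and equals $x-x_0$ at both ends of $I$. The previous estimate gives
\[|\varphi_k(x)-(x-x_0)|\leq\frac{2\cdot2^n\cdot2^{k+1}}{2^{n-1}}=2^{k+3}.\]

Let $E'$ be the union of the $y$-ranges of the boxes of this class with level at most $n-5$. For an ordinate $y$ in the storey, let $h(y)$ be the smaller of the two measures $|J\setminus E'|$, where $J$ joins $y$ to the bottom or to the top of the storey. The function $h$ is $1$-Lipschitz and is constant on each interval in $E'$. The $y$-ranges of level $k$ have length at most $2^{k/2}$ and period $2^{k+5}$. By Lemma~\ref{lem:separation}, at most $|J|/2^{k-1}$ of them meet $J$. Hence
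\[|J\cap E'|\leq|J|\sum_{k\geq10}2^{1-k/2}\leq|J|/2.\]
By Lemma~\ref{lem:separation} again, $h\geq2^{k-2}$ on each box of level $k$ inside the storey.

Set $\varphi(\cdot,y)=\varphi_k$ when $h(y)=2^{k-2}$, and interpolate affinely in $h$ between consecutive values of $k$. Use $\varphi_2=x-x_0$ when $h\leq1$, and $\varphi_{n-5}$ when $h\geq2^{n-7}$. Then (i) holds. The slope in $h$ is at most $(2^{k+3}+2^{k+4})/2^{k-2}=96$, which gives (ii). On a box of level $k$, the function $\varphi$ is a fixed convex combination of functions $\varphi_{k'}$ with $k'\geq k$, which gives (iii).

Put $g(i)=s_{0,j}s_{1,j}\cdots s_{i-1,j}$. For an edge of the storey from $p$ to $p'\in\{p+e,p+w\}$, define its label as
\[g(\lfloor\varphi(p)\rfloor)^{-1}\,g(\lfloor\varphi(p')\rfloor).\]
These labels have length at most $97$ and satisfy (R1). They spell $(s_{i,j})_i$ along the bottom and the top. They are trivial on the sides and on every box inside the storey.

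Each face of the grid now takes its labels from the storey containing it in the smallest box of the class that contains it. A face in no box takes trivial labels. The outer labels along the boundary of every box are then trivial. The two faces adjacent to an unmarked edge use the same storey, or both lie in no box. So (R1)--(R5) hold. \qed

\section{Covers in codimension two}\label{sec:codim2}

Fix a finitely generated module $M$ with $\dim_\CC\VV(M)\leq d-2$.

\subsection{Two recurrences}

\begin{lemma}\label{lem:normal}
After a change of basis of $\ZZ^d$, the ideal $\Ann M$ contains elements $f_1,f_2$ of the following form. The element $f_i$ is a polynomial in $u_i$ of degree $a_i\geq1$ over $\ZZ[u_3^{\pm1},\dots,u_d^{\pm1}]$, and its leading and constant coefficients are nonzero integers.
\end{lemma}

\begin{proof}
This is Noether normalization. The ring $Q=(R/\Ann M)\otimes\QQ$ has Krull dimension at most $d-2$. Choose a nonzero element of $\Ann M$ and a basis whose first coordinate is injective on its support. Its extreme coefficients in $u_1$ are monomials, so $Q$ is finite over $\QQ[u_2^{\pm1},\dots,u_d^{\pm1}]$. By dimension, the map from this ring to $Q$ has nonzero kernel. Repeating the argument in the last $d-1$ variables makes $Q$ finite over $\QQ[u_3^{\pm1},\dots,u_d^{\pm1}]$. Take a monic equation of positive degree for $u_i+u_i^{-1}$ over this ring, and multiply it by a power of $u_i$ and a suitable nonzero integer.
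\end{proof}

Write $X_M=\{x\in(\TT^k)^{\ZZ^d}:Ax=0\}$, where $A$ has $l$ rows. We may assume that these include the rows of $f_1I_k$ and $f_2I_k$. Let $\|A\|$ be the sum of the norms $\|\cdot\|_1$ of its entries. For $v\colon\ZZ^d\to\ZZ^l$, let $v_1,v_2$ be the parts of $v$ indexed by these two blocks of rows. We call $v$ \define{compatible} if its entries are bounded by $\|A\|$ and
\[f_iv=Av_i\qquad(i=1,2).\]
This is a condition of finite type, and it implies $f_1v_2=f_2v_1$.

All functions below are assumed to be bounded on each column $\{p\}\times\ZZ^{d-2}$. A function ``on'' a subset of $\ZZ^2$ means a function on the corresponding columns. Let $W=[0,a_1)\times[0,a_2)$, and let $\|\xi\|_p$ be the supremum norm of $\xi$ on $p+W$.

For compatible $v$, let $\mathcal S_v$ be the set of $\xi\colon\ZZ^d\to\CC^k$ with $f_1\xi=v_1$ and $f_2\xi=v_2$. Every function on $p+W$ extends uniquely to an element of $\mathcal S_v$. Indeed, the first recurrence extends it to a horizontal strip of height $a_2$, and the second extends it to the plane. Then $f_1\xi-v_1$ vanishes on the strip and is annihilated by $f_2$, so it vanishes everywhere.

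Let $\mathcal H$ be the space of scalar solutions of $f_1h=f_2h=0$, with the norm $\|\cdot\|_0$. Note that $\|h\|_p=\|u^ph\|_0$. For $\xi,\xi'\in\mathcal S_v$ we have $\xi-\xi'\in\mathcal H^k$ and, by compatibility, $A\xi-v\in\mathcal H^l$. Restriction to $W$ identifies $\mathcal H$ with $\ell^\infty(\ZZ^{d-2},\CC^{a_1a_2})$. Under this identification the elements of $R$ act by commuting matrices over $\QQ[u_3^{\pm1},\dots,u_d^{\pm1}]$.

\subsection{A splitting with polynomial bounds}
The operators $u_1,u_2$ on $\mathcal H$ need not have a spectral gap at the unit circle. The next lemma replaces their stable and unstable projections up to a given time $L$.

\begin{lemma}\label{lem:splitting}
There is an integer $C\geq1$ with the following property. For $L\geq2$ and $i=1,2$ there are operators $P^L_{i,+},P^L_{i,-}$ on $\mathcal H$, given by convolution with summable matrix kernels on $\ZZ^{d-2}$, such that
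\[P^L_{i,+}+P^L_{i,-}=1,\qquad\|u_i^jP^L_{i,\pm}\|\leq L^C\quad\text{for }0\leq\pm j\leq L.\]
All these operators, for all $L$, commute with each other and with $R$.
\end{lemma}

\begin{proof}
Put $b=a_1a_2$, and let $S(z)\in\operatorname{GL}_b(\CC)$, for $z\in\Sph^{d-2}$, be the matrix of $u_i$. Fix $z_0$. One of the $b+1$ radii $1+m/(bL)$, $0\leq m\leq b$, is at distance at least $1/(2bL)$ from the moduli of all eigenvalues of $S(z_0)$. By Cramer's rule, $\|(\zeta-S(z))^{-1}\|=O(L^b)$ for $\zeta$ on the circle of that radius and $z=z_0$. The same bound then holds for $z$ in a ball of radius $cL^{-b}$ about $z_0$, where $c>0$ is independent of $L$ and $z_0$.

Take a smooth partition of unity $(\chi_\alpha)$ subordinate to $L^{O(1)}$ such balls, with derivatives of order at most $d$ bounded by $L^{O(1)}$. Let $\rho_\alpha$ be the corresponding radii and put
\[F_j(z)=\sum_\alpha\frac{\chi_\alpha(z)}{2\pi\sqrt{-1}}\oint_{|\zeta|=\rho_\alpha}\zeta^j(\zeta-S(z))^{-1}\,d\zeta.\]
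For $|j|\leq L$ we have $|\zeta^j|\leq3$, so the derivatives of $F_j$ of order at most $d$ are bounded by $L^{O(1)}$. Hence so is the sum of the norms of its Fourier coefficients.

Let $P^L_{i,+}$ and $P^L_{i,-}$ have symbols $F_0$ and $1-F_0$. The residue theorem gives $S^jF_0=F_j$ for $j\geq0$ and $S^j(1-F_0)=-F_j$ for $j<0$. This proves the bounds. Each $F_0(z)$ is a polynomial in $S(z)$, which proves the commutation statements.
\end{proof}

For $\sigma\in\{+,-\}^2$ define $P_{n,\sigma}=P^{100L_n}_{1,\sigma_1}P^{100L_n}_{2,\sigma_2}$. These four operators sum to $1$, and they act componentwise on $\mathcal H^k$ and $\mathcal H^l$. Given $\xi_\sigma\in\mathcal S_v$, we may thus form the affine combination
\[\sum_\sigma P_{n,\sigma}\xi_\sigma:=\xi^0+\sum_\sigma P_{n,\sigma}(\xi_\sigma-\xi^0)\in\mathcal S_v,\]
which does not depend on the choice of $\xi^0\in\mathcal S_v$.

\subsection{Proof of Theorem~\ref{thm:B}}
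We expand real numbers in base $B=2^{4(4C+2)}$. With $\delta_n=B^{-\tau_n}$ we have
\begin{equation}\label{eq:rate}
L_n^{4C+1}\delta_n=O(4^{-n}).
\end{equation}
All implied constants below are independent of $n$ and of the configuration.

\smallskip\noindent\emph{The cover.}
Let $D_A\subset\ZZ^2$ be the projection of the union of the supports of the entries of $A$. Choose a square $D_0$ containing $W$, $W+e_1$, $W+e_2$ and $W+D_A$, and a square $D$ containing $D_0$ and $D_0+D_A$. Consider the following verifier.
\begin{itemize}
\item $\Sigma$ consists of the $\ZZ^l$-valued functions on $D_0$ with entries bounded by $\|A\|$. These are the carries.
\item $\Delta$ consists of the functions on $D$ with values in $\{0,\dots,B-1\}^k$. These are the digits.
\item $(b,t,b')\in\mathcal R$ when $b'=Bb-At$ on $D_0$.
\item $(t,t')\in\mathcal E_e$ when $t'(p)=t(p+e)$ for all $p\in D\cap(D-e)$.
\end{itemize}
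Take $Y$ from Theorem~\ref{thm:network}. Let $Y_0\subset Y$ consist of the configurations whose input has the form $s(q)=v(q+\cdot)|_{D_0}$ for a compatible $v$. This is again an SFT. We shall define a factor map $Y_0\to X_M$.

\smallskip\noindent\emph{Approximate solutions.}
Fix a point of $Y_0$, with data $\theta,v,r$. For each segment choose symbols as in Definition~\ref{def:accept}. At the point $q=V+ie$ of a segment of level $n$, define a function on $q+D$ by
\[y_q(q+p)=\sum_{j<\tau_n}B^{-j-1}t_{i,j}(p).\]
Let $\xi_n(q)\in\mathcal S_v$ agree with $y_q$ on $q+W$. At an endpoint this depends only on $n$ and the memory, so it is the same for all segments of level $n$ ending there.

For $i<2^n$, iterating $\mathcal R$ gives $s_{i,\tau_n}=B^{\tau_n}(v-Ay_q)(q+\cdot)$ on $D_0$. So $|Ay_q-v|\leq\|A\|\delta_n$ on $q+D_0$. The difference $\xi_n(q)-y_q$ vanishes on $q+W$, and its images under $f_1$ and $f_2$ are $O(\delta_n)$ on $q+D_0$. By the two recurrences it is itself $O(\delta_n)$ on $q+D_0$. Moreover $y_q=y_{q+e}$ on $q+e+W$, by $\mathcal E_e$. Since the operators $u_i^{\pm1}$ and $A$ are bounded on $\mathcal H$, we obtain
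\begin{equation}\label{eq:step}
\|\xi_n(q)-\xi_n(q')\|_q=O(\delta_n),\qquad\|A\xi_n(q)-v\|_q=O(\delta_n)
\end{equation}
for any two adjacent points $q,q'$ of the segment. If $V$ is an endpoint at both levels $n$ and $n+1$, the two values share their first $\tau_n$ digits, so
\begin{equation}\label{eq:levels}
\|\xi_n(V)-\xi_{n+1}(V)\|_V\leq\delta_n.
\end{equation}

\smallskip\noindent\emph{Convergence.}
Call a node $q_n(z)$ \define{$\sigma$-upstream} if $z\equiv\theta\pmod{2L_n}$ and
\[10L_n\leq-\sigma_iz_i\leq20L_n\qquad(i=1,2).\]
For each $n$ and $\sigma$ choose such a node $q_{n,\sigma}$, and put
\[\Xi_n=\sum_\sigma P_{n,\sigma}\,\xi_n(q_{n,\sigma}).\]
We claim that $\|\Xi_n-\Xi_{n+1}\|_0=O(4^{-n})$ for all choices of nodes. Since the operators commute,
\[\Xi_n-\Xi_{n+1}=\sum_{\sigma,\sigma'}P_{n,\sigma}P_{n+1,\sigma'}\bigl(\xi_n(q_{n,\sigma})-\xi_{n+1}(q_{n+1,\sigma'})\bigr).\]

Fix $\sigma,\sigma'$ and write the two nodes as $q_n(z)$ and $q_{n+1}(z')$. Go monotonically from $z$ to $z'$ by steps $\pm2L_ne_i$. Each step is a sum of two vectors $\pm L_nw$, so Lemma~\ref{lem:connected} gives a path of segments of level $n$ from $q_n(z)$ to $q_n(z')$, and from there to $q_{n+1}(z')$. This path has length $O(L_n)$ and stays within $5L_n$ of the rectangle with corners $z,z'$.

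As $L_{n+1}=4L_n$, every point $q$ of the path has $|q_i|\leq85L_n$. If $\sigma_i=\sigma_i'$, then also $-\sigma_iq_i>0$. So for each $i$, at least one of $-\sigma_iq_i$ and $-\sigma'_iq_i$ lies in $[0,100L_n]$. Pairing $u_i^{-q_i}$ with the corresponding factor in Lemma~\ref{lem:splitting}, we get, for every $h\in\mathcal H^k$,
\[\|P_{n,\sigma}P_{n+1,\sigma'}h\|_0\leq\|u^{-q}P_{n,\sigma}P_{n+1,\sigma'}\|\,\|h\|_q\leq(400L_n)^{4C}\|h\|_q.\]
Apply this to the $O(L_n)$ increments~\eqref{eq:step} along the path, and to the final increment~\eqref{eq:levels}. The claim follows from~\eqref{eq:rate}.

Therefore $\Xi_n$ converges to some $\xi\in\mathcal S_v$. The limit does not depend on the nodes, since the claim allows independent choices at levels $n$ and $n+1$. Lemma~\ref{lem:splitting} also gives
\begin{equation}\label{eq:upstream}
\|P_{n,\sigma}h\|_0\leq(100L_n)^{2C}\|h\|_{q_{n,\sigma}}\qquad(h\in\mathcal H).
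\end{equation}
Together with~\eqref{eq:step} and~\eqref{eq:rate}, this shows that
\[A\Xi_n-v=\sum_\sigma P_{n,\sigma}\bigl(A\xi_n(q_{n,\sigma})-v\bigr)\longrightarrow0.\]
So $A\xi=v$, and $\operatorname{Re}\xi\bmod1$ belongs to $X_M$. This defines a map $\pi\colon Y_0\to X_M$.

\smallskip\noindent\emph{Equivariance and continuity.}
The construction commutes with $\ZZ^{d-2}$. Given a translation of $\ZZ^2$, for large $n$ we can choose nodes that are upstream both before and after translating. The operators $P_{n,\sigma}$ commute with translations, and all the norms $\|\cdot\|_p$ on $\mathcal H$ are equivalent. Since $\xi$ is independent of the nodes, $\pi$ is equivariant.

Now choose the nodes of level $n$ as a function of $\theta\bmod2L_n$. For fixed $n$, the values of $\xi_n(q_{n,\sigma})$ on $W$ are uniformly bounded, and each is a locally constant function on $Y_0$. The kernels of the $P_{n,\sigma}$ are summable, so $\Xi_n(0)$ is continuous on $Y_0$. The convergence is uniform, so $\xi(0)$ is continuous. By equivariance, $\pi$ is continuous.

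\smallskip\noindent\emph{Surjectivity.}
Let $x\in X_M$, lift it to $\tilde x\colon\ZZ^d\to[0,1)^k$, and put $v=A\tilde x$. Then $v$ is compatible and $\tilde x\in\mathcal S_v$. Let $\tilde x_j$ be the fractional part of $B^j\tilde x$, and set
\[t_j=B\tilde x_j-\tilde x_{j+1},\qquad b_j=A\tilde x_j.\]
The $t_j$ are the digits of $\tilde x$. We have $b_0=v$ and $b_{j+1}=Bb_j-At_j$, so the $b_j$ are integer valued, and they are bounded by $\|A\|$. Take phase $0$ and $r(V,j)=t_j(V+\cdot)|_D$. The windows of $b_j$ and $t_j$ show that all segments are accepted. By Theorem~\ref{thm:network}, these data come from a point of $Y_0$.

For this point $\|\xi_n(q)-\tilde x\|_q\leq\delta_n$ at every node $q$ of level $n$. By~\eqref{eq:upstream} and~\eqref{eq:rate}, $\Xi_n\to\tilde x$, so the point is mapped to $x$. Thus $\pi$ is an SFT cover.

Finally, if $X_M$ is a torus, then $R/\Ann M$ is a ring of integer matrices. So $\VV(M)$ is finite, and the theorem applies whenever $d\geq2$. \qed

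\section{The classification and its consequences}\label{sec:classification}

The remaining case follows from the homoclinic construction of Lind, Schmidt and Verbitskiy. We use their result in the following form~\cite[Proposition 2.2 and Lemma 3.1]{LSV}. If $f\in R$ is irreducible and $\dim\UU(f)\leq d-2$, then there is $g\in R\setminus(f)$ such that $g/f$ has an absolutely convergent Fourier series on $\Sph^d$.

\begin{lemma}[after \cite{LSV}]\label{lem:atoral}
Let $f$ be as above and let $M$ be a finitely generated module whose only associated prime is $(f)$. Then $X_M$ is a factor of a full shift.
\end{lemma}

\begin{proof}
The module $M$ embeds in its localization at $(f)$. This is a finitely generated torsion module over a discrete valuation ring, hence a finite sum of cyclic modules. Clearing denominators embeds $M$ in a finite sum of modules $R/(f^m)$. So it suffices to treat $X_{f^m}$.

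Let $\Psi$ be the convolution operator with symbol $(g/f)^m$. Its kernel is real and summable, and $f^m\Psi=g^m$. Hence $v\mapsto\Psi v\bmod1$ is a continuous equivariant map into $X_{f^m}$, defined on the full shift of integer functions bounded by $\|f^m\|_1$. If $\tilde x$ lifts $x\in X_{f^m}$ to $[0,1)$, this map sends $f^m\tilde x$ to $g^mx$. Multiplication by $g^m$ is injective on $R/(f^m)$, so it is surjective on $X_{f^m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Necessity is Proposition~\ref{prop:obstruction}. Suppose that $\dim\UU(M)\leq d-2$. By primary decomposition, $M$ embeds in a finite sum of finitely generated modules $M_i$, each having a single associated prime $\mathfrak p_i$, which is associated to $M$. Thus $X_M$ is a factor of $\prod_iX_{M_i}$, and it suffices to cover each $X_{M_i}$. We have $\VV(M_i)=\VV(R/\mathfrak p_i)$ and $\mathfrak p_i\neq0$.

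If $\mathfrak p_i$ is principal, apply Lemma~\ref{lem:atoral}. Otherwise $\dim_\CC\VV(M_i)\leq d-2$, and for $d\geq2$ we apply Theorem~\ref{thm:B}. For $d=1$ this variety is empty, so a nonzero integer annihilates $M_i$. Then the coordinates of $X_{M_i}$ lie in a finite group, and $X_{M_i}$ is itself an SFT.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The new variables act on $M$ as the identity, so the induced action has unitary variety $\UU(M)\times\{1\}^t$. Theorem~\ref{thm:A} in dimension $d+t$ gives the first statement. We always have $\dim\UU(M)\leq d$, with equality exactly when $\Ann M=0$. For finitely generated $M$, this is also the condition for infinite entropy~\cite{LSW}.
\end{proof}

\begin{corollary}
Among finitely generated algebraic $\ZZ^d$-actions, the existence of an SFT cover passes to closed invariant subgroups and to group extensions. It can be decided from a presentation matrix.
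\end{corollary}

\begin{proof}
For a submodule $N\subset M$ we have $\UU(M)=\UU(N)\cup\UU(M/N)$, which gives the first claim. If $A$ presents $M$ on $k$ generators, then $\UU(M)=\{z\in\Sph^d:\operatorname{rank}A(z)<k\}$. The dimension of this set is computable by the Tarski--Seidenberg theorem.
\end{proof}

\begin{example}
Let $d\geq2$, $c\in\ZZ$ and $f=c-\sum_{i=1}^d(u_i+u_i^{-1})$. If $|c|\geq2d$, then $\UU(f)$ has at most one point. If $|c|<2d$, then $f$ changes sign on $\Sph^d$ and $\dim\UU(f)=d-1$. So $X_f$ has an SFT cover exactly when $|c|\geq2d$, although its entropy is always finite.
\end{example}

\begin{example}
Let $S$ be a nonhyperbolic toral automorphism, such as a shear of $\TT^2$ or the companion matrix of $u^4-u^3-u^2-u+1$ on $\TT^4$. It is not a factor of a $\ZZ$-SFT, and the results of~\cite{Hochman,BCR} simulate it with a $\ZZ^3$-SFT. By Theorem~\ref{thm:B}, the $\ZZ^2$-action generated by $S$ and any automorphism commuting with it, including the identity, is a factor of a $\ZZ^2$-SFT.
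\end{example}

Our covers leave freedom in the labels and in the digits, and we make no claim about their entropy. The analogue of~\cite[Problem 6.6]{LindS} for the actions in Theorem~\ref{thm:A} is not addressed here.

\begin{question}
If $\dim\UU(M)\leq d-2$, does $X_M$ have an SFT cover with the same topological entropy?
\end{question}

\begin{thebibliography}{99}

\bibitem{AW} R.~L. Adler and B.~Weiss. Similarity of automorphisms of the torus. \emph{Mem. Amer. Math. Soc.} 98, 1970.

\bibitem{AS} N.~Aubrun and M.~Sablik. Simulation of effective subshifts by two-dimensional subshifts of finite type. \emph{Acta Appl. Math.} 126:35--63, 2013.

\bibitem{ASadic} N.~Aubrun and M.~Sablik. Multidimensional effective S-adic systems are sofic. arXiv:1103.0895.

\bibitem{BCR} S.~Barbieri, N.~Carrasco-Vargas and C.~Rojas. Effective dynamical systems beyond dimension zero and factors of SFTs. arXiv:2401.07973.

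\bibitem{BSS} S.~Barbieri, M.~Sablik and V.~Salo. Self-simulable groups. arXiv:2104.05141.

\bibitem{Bowen} R.~Bowen. Markov partitions for Axiom A diffeomorphisms. \emph{Amer. J. Math.} 92:725--747, 1970.

\bibitem{BHMV} V.~Bruy\`ere, G.~Hansel, C.~Michaux and R.~Villemaire. Logic and $p$-recognizable sets of integers. \emph{Bull. Belg. Math. Soc. Simon Stevin} 1:191--238, 1994.

\bibitem{CGPV} A.~Callard, P.~Guillon, L.~Paviet Salomon and P.~Vanier. Pimp my fixpoint: sofic realization of multidimensional substitution-based shift spaces. arXiv:2609.28207.

\bibitem{CL} J.~H. Conway and J.~C. Lagarias. Tiling with polyominoes and combinatorial group theory. \emph{J. Combin. Theory Ser. A} 53:183--208, 1990.

\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen. Effective closed subshifts in 1D can be implemented in 2D. In \emph{Fields of Logic and Computation}, pages 208--226. Springer, 2010.

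\bibitem{ES} M.~Einsiedler and K.~Schmidt. Markov partitions and homoclinic points of algebraic $\ZZ^d$-actions. \emph{Proc. Steklov Inst. Math.} 216:259--279, 1997.

\bibitem{Hochman} M.~Hochman. On the dynamics and recursive properties of multidimensional symbolic systems. \emph{Invent. Math.} 176:131--167, 2009.

\bibitem{LindS} D.~Lind and K.~Schmidt. A survey of algebraic actions of the discrete Heisenberg group. arXiv:1502.06243.

\bibitem{LSV} D.~Lind, K.~Schmidt and E.~Verbitskiy. Homoclinic points, atoral polynomials, and periodic points of algebraic $\ZZ^d$-actions. \emph{Ergodic Theory Dynam. Systems} 33:1060--1081, 2013. arXiv:1108.4989.

\bibitem{LSW} D.~Lind, K.~Schmidt and T.~Ward. Mahler measure and entropy for commuting automorphisms of compact groups. \emph{Invent. Math.} 101:593--629, 1990.

\bibitem{LiS} E.~Lindenstrauss and K.~Schmidt. Symbolic representations of nonexpansive group automorphisms. \emph{Israel J. Math.} 149:227--266, 2005.

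\bibitem{Mozes} S.~Mozes. Tilings, substitution systems and dynamical systems generated by them. \emph{J. Analyse Math.} 53:139--186, 1989.

\bibitem{Schmidt} K.~Schmidt. \emph{Dynamical Systems of Algebraic Origin}. Birkh\"auser, 1995.

\bibitem{SV} K.~Schmidt and E.~Verbitskiy. Abelian sandpiles and the harmonic model. \emph{Comm. Math. Phys.} 292:721--759, 2009.

\end{thebibliography}

\end{document}
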